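\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[An attractor for the cubic NLS]{A compact global attractor for the $1d$ defocusing cubic nonlinear Schr\"odinger equation with a potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study all finite-mass solutions of the $1d$ defocusing cubic nonlinear Schr\"odinger equation with a short-range potential, with no assumption on the spectrum. We prove that whatever does not escape at a positive speed converges in $L^2$ to a compact subset of $H^1$ which depends only on the potential. In particular, there are no slowly spreading states, and all but a bounded amount of mass is radiated. For a generic potential with one eigenvalue, every small $L^2$ solution converges in this sense to a single ground state, up to a phase. The main tool is a monotonicity formula which bounds the total absolute flux of mass through a parabola.
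\end{abstract}
\maketitle

\section{Introduction}

We consider the defocusing cubic nonlinear Schr\"odinger equation (NLS) on the line with a real decaying potential,
\begin{equation}\label{NLS}
i\partial_tu+\partial_{xx}u=Vu+2|u|^2u,\qquad u(0)=u_0\in L^2(\R).
\end{equation}
Up to time reversal and a constant factor, this is the defocusing case of the equation in G.~Chen \cite{Ch}. There, small $H^1$ solutions of finite variance are shown to split into a solitary wave and radiation, provided that $H=-\partial_{xx}+V$ is generic and has exactly one eigenvalue. Here we drop the smallness, the weight, the regularity and the spectral hypothesis. We have two aims:
\begin{itemize}
\item to show that the non-radiative part of every solution is localized, and converges to a compact set which is the same for all solutions;
\item to identify this set at small mass for the potentials of \cite{Ch}.
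\end{itemize}

\subsection{Background and previous results}
Equation \eqref{NLS} is globally well-posed in $L^2$ and conserves the mass $M=\int|u|^2\,dx$. The soliton resolution conjecture predicts that its solutions decompose into a standing wave and radiation. The cubic term is long-range, so the radiation does not behave like a free wave.

\subsubsection{Long-time asymptotics}
For $V=0$ the equation is integrable, and Deift--Zhou \cite{DZ} proved modified scattering for data in a weighted Sobolev space. For $L^2$ data, Ifrim--Tataru \cite{IT} obtained a global $L^6$ bound. Recently X.~Chen \cite{XC} found the asymptotics of all $L^2$ solutions, and showed that the usual logarithmic phase correction can fail in this class. These works concern $V=0$, and a potential destroys the integrability. With a potential and no eigenvalue, modified scattering of small localized solutions is proved in Germain--Pusateri--Rousset \cite{GPR} and Chen--Pusateri \cite{CP}, among others. The paper \cite{Ch} adds one eigenvalue. It is motivated in part by the problem of extending the perturbation theory of \cite{DZ2} to situations with solitons; see Deift \cite{Dei}.

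\subsubsection{Solitons and attractors}
For small $H^1$ data and several eigenvalues, Cuccagna--Maeda \cite{CM} proved local convergence to a standing wave, under a Fermi golden rule, a non-resonance condition and a repulsivity condition. Such results do not describe the region $1\ll|x|\ll t$.

For large data, Tao \cite{Tao08} constructed a compact global attractor for defocusing equations with a potential. His theorem concerns radial $H^1$ solutions in dimension $d\ge11$ and short-range powers, and uses the strong dispersion of high dimensions. In low dimensions, the difficulty is to exclude mass which drifts to infinity with zero asymptotic speed. For $d=1$ and powers above the quintic one, Soffer--Stewart \cite{SS} showed that a bounded $H^1$ solution is a free wave plus a \emph{weakly localized} part, which is confined to $|x|\le t^{1/2+}$. For linear equations with time-dependent potentials, Stewart--Soffer \cite{StS} localized the kinetic energy of this part. The localization of its mass is left open in both papers.

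\subsection{Main result}
\subsubsection*{Assumptions on potentials}
Throughout, $V$ is real and Lipschitz, tends to zero at infinity, and satisfies
\begin{equation}\label{V}
|V'(x)|\le B\jx^{-4}.
\end{equation}
There is no restriction on the size of $V$, on its eigenvalues, or on a resonance at zero.

\subsubsection{Trapped solutions}
We call a solution $U$ of \eqref{NLS} \emph{trapped} if
\[
\lim_{R\to\infty}\ \sup_{t\in\R}\int_{|x|\ge R}|U(t,x)|^2\,dx=0,
\]
and we set
\[
\A:=\{U(0):\ U\text{ is a trapped }L^2\text{ solution}\}.
\]
This set is invariant under the flow and contains all $L^2$ standing waves. For any solution $u$, let $\Omega(u)$ be the set of weak $L^2$ limit points of $u(t)$ as $t\to\infty$.

\subsubsection{Main theorems}
\begin{thm}\label{thm:main}
Assume \eqref{V}.
\begin{enumerate}
\item[(i)] The set $\A$ is compact in $H^1(\R)$. There is $C=C(V)$ such that
\begin{equation}\label{tail}
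\int_{|x|\ge R}|U_0|^2\,dx\le\frac CR\qquad\text{for all }U_0\in\A,\ R>0.
\end{equation}
\item[(ii)] For every $u_0\in L^2$ we have $\Omega(u)\subset\A$. All elements of $\Omega(u)$ have the same mass $M_\infty$, and
\begin{equation}\label{conv}
\lim_{\delta\to0^+}\ \limsup_{t\to\infty}\ \dist_{L^2}\big(\one_{|x|\le\delta t}\,u(t),\,\Omega(u)\big)=0.
\end{equation}
\item[(iii)] If $u_0\in H^1$, then also $\dist_{L^\infty}(u(t),\Omega(u))\to0$ as $t\to\infty$.
\end{enumerate}
\end{thm}

Thus the mass $M-M_\infty$ leaves with positive speed. The remaining mass $M_\infty$ is bounded by a constant depending only on $V$. It stays at bounded distance from the origin, and it is asymptotically smoother than the data.

Now suppose that $H$ has exactly one eigenvalue, with normalized real eigenfunction $\phi$. Let $Q[z]=z\phi+O(|z|^3)$ be the small nonlinear ground states, recalled in Appendix \ref{app:bound}.

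\begin{thm}\label{thm:small}
Let $V$ be smooth, with $V$ and $V'$ decaying exponentially. Assume that $H$ has exactly one negative eigenvalue and no resonance at zero. There is $\epsilon_0>0$ with the following property. Let $u$ be an $L^2$ solution with $M_\infty\le\epsilon_0$, for instance any solution with $M\le\epsilon_0$, and put $z(t)=\int\phi\,u(t)\,dx$. Then $|z(t)|$ converges as $t\to\infty$, and
\[
\lim_{\delta\to0^+}\ \limsup_{t\to\infty}\big\|\one_{|x|\le\delta t}\,u(t)-Q[z(t)]\big\|_{L^2}=0.
\]
If $u_0\in H^1$, then also $\|u(t)-Q[z(t)]\|_{L^\infty}\to0$.
\end{thm}

\begin{rem}
The rate in \eqref{tail} is optimal. If $V$ has compact support and $H$ has a negative eigenvalue, a minimizer of $\int(|Q'|^2+V|Q|^2+|Q|^4)$ over $\dot H^1\cap L^4$ is a static solution. Its modulus equals $(|x|+c_\pm)^{-1}$ near $\pm\infty$. The defocusing sign is also needed, since for $V=0$ the focusing equation has standing waves of every mass.
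\end{rem}

\begin{rem}
Theorem \ref{thm:main} stops short of soliton resolution. It reduces the non-radiative half of that conjecture to the statement that every trapped solution is a standing wave, and we prove this statement only in the setting of Theorem \ref{thm:small}. We also give no profile and no decay rate for the radiation. For small weighted data, \cite{Ch} provides both.
\end{rem}

\subsection{Sketch of the ideas}
\subsubsection{The signed mass}
The usual Morawetz functional is the momentum in an exterior region. A wave of frequency $k$ contributes $|k|$ times its mass when it crosses the boundary, so slow waves are nearly invisible. What we need is the multiplier $\operatorname{sgn}k$, for which every crossing counts with its full mass. Since
\[
\frac\pi2\operatorname{sgn}k=\int_0^\infty\frac{k}{k^2+\lambda^2}\,d\lambda,
\]
we look for a nonlinear version of $k/(k^2+\lambda^2)$. It is $\Im(\bar us)$, where $s$ solves the Riccati equation $s'=\lambda s-u+\bar us^2$ and vanishes at $+\infty$. The function $s(x)$ depends only on $u$ to the right of $x$. Hence it does not see the core of the potential, where integrability fails.

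The density $\bar us$ is classical \cite{ZS}; for $L^2$ potentials see Denisov \cite{Den}. The idea of deriving local smoothing from such densities is taken from Harrop-Griffiths--Killip--Vi\c san \cite{HKV}. The point here is that, for data of any size and for every $\lambda>0$, the current is a sum of squares plus a second derivative (Lemma \ref{lem:pos}). This makes the estimate global in time and integrable in $\lambda$ down to zero.

\subsubsection{Localization}
As in \cite{SS}, we place the boundary at a moving point $x\sim X(t)$. The signed mass beyond $X(t)$ is then increasing up to an error $O(X^{-3})$, and its increase bounds the absolute flux of mass (Section \ref{sec:flux}). We use three kinds of boundary. With $X=t^{1/2}$, the exterior mass converges. With a boundary that dips to $X=R$ at one time, the mass between $R$ and $t^{1/2}$ is $O(1/R)$. With boundaries following the rays $x=ct$, we exclude mass of zero asymptotic speed beyond $t^{1/2}$. For this last step it is essential that the flux bound also applies to the low-frequency part of the mass, uniformly in the frequency.

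\subsubsection{Regularity and rigidity}
Trapped solutions gain regularity by an incoming/outgoing Duhamel argument in the manner of Tao \cite{Tao04}; the tail bound \eqref{tail} makes it converge. For Theorem \ref{thm:small} we combine the virial estimate of Kowalczyk--Martel--Mu\~noz \cite{KMM} with a smoothing estimate of the type in Mizumachi \cite{Mi}, following an idea of Cuccagna--Maeda \cite{CM2}.

\subsection{Outline of the paper}
Section \ref{sec:prelim} sets up the Riccati equation and its conservation law. Section \ref{sec:flux} proves the flux estimates, and Section \ref{sec:rad} applies them to the radiation. Theorem \ref{thm:main} is proved in Section \ref{sec:att} and Theorem \ref{thm:small} in Section \ref{sec:small}. The appendices collect facts on bound states and on the Cauchy problem.

\subsection*{Notations}
We write $\rho=|u|^2$ and $(f,g)=\int\bar fg\,dx$. A prime denotes $\partial_x$. Unless stated otherwise, implicit constants depend only on $V$. Fix $\vartheta\in C_c^\infty(\R)$ which is positive on $(1,2)$, vanishes elsewhere, and has $\int\vartheta^4=1$. We set
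\[
\chi(x)=\int_{-\infty}^x\vartheta^4,\qquad\chi_X(x)=\chi(x/X),\qquad\vartheta_X(x)=\vartheta(x/X).
\]

\section{Preliminaries}\label{sec:prelim}

\subsection{The Riccati equation}
For $v\in L^2(\R)$ and $\Re\lambda>0$, consider
\begin{equation}\label{ric}
s'=\lambda s-v+\bar vs^2.
\end{equation}
Given a solution with $|s|<1$, we put
\[
p=\bar vs,\qquad S=\frac{|s|^2}{1-|s|^2},\qquad\ell=\tfrac12\log(1+S),\qquad m(x)=\int_x^\infty|v|^2.
\]

\begin{lem}\label{lem:ric}
There is a solution $s\in H^1$ of \eqref{ric} with $\sup|s|<1$ and the following properties.
\begin{enumerate}
\item[(i)] The map $v\mapsto s$ is Lipschitz from bounded subsets of $L^2$ to $L^2\cap L^\infty$, and $s$ is analytic in $\lambda$.
\item[(ii)] We have $\Re p=(\Re\lambda)S-\ell'$, and
\[
\int_x^\infty S\le\frac{m(x)}{(\Re\lambda)^2},\qquad\int_x^\infty|p|\le\frac{m(x)}{\Re\lambda}.
\]
\item[(iii)] $\displaystyle\int_0^\infty\Big|\Im\int_x^\infty p\,dy\Big|\,d\lambda\le\frac\pi2\,m(x)$.
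\item[(iv)] For real $\lambda$, we have $\lambda s\rightharpoonup v$ in $L^2$ as $\lambda\to\infty$, and $\lambda\int_x^\infty|p|\to0$ as $\lambda\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $v$ first have compact support, and solve \eqref{ric} from the right, starting with $s=0$. We have
\[
(|s|^2)'=2(\Re\lambda)|s|^2-2(1-|s|^2)\Re p.
\]
So $y=1-|s|^2$ obeys $y'\le2y\Re p$ and stays positive as $x$ decreases. Thus $s$ is global, and the same formula gives the identity in (ii). Integrating it,
\begin{equation}\label{Rep}
\ell(x)+\Re\lambda\int_x^\infty S=\Re\int_x^\infty p\le\int_x^\infty|p|\le m(x)^{1/2}\Big(\int_x^\infty S\Big)^{1/2}.
\end{equation}
This proves (ii), and also $\ell\le m/\Re\lambda$. For two such functions $v_1,v_2$,
\begin{equation}\label{diff}
(s_1-s_2)(x)=\int_x^\infty e^{-\int_x^y(\lambda+\bar v_1(s_1+s_2))}\big[(v_1-v_2)-(\bar v_1-\bar v_2)s_2^2\big](y)\,dy.
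\end{equation}
The $L^1$ norm of $\bar v_1(s_1+s_2)$ is bounded by (ii), so \eqref{diff} gives (i). All of this extends to $v\in L^2$ by density.

The function $f(\lambda)=\int_x^\infty p$ is analytic in $\Re\lambda>0$. It has $\Re f\ge0$ by \eqref{Rep}, and $|f|\le m(x)/\Re\lambda$. By the Herglotz theorem, $f(\lambda)=\int(\lambda-ik)^{-1}d\nu(k)$ with $\nu\ge0$ and $\nu(\R)\le m(x)$. For real $\lambda$ we get $\Im f=\int k(k^2+\lambda^2)^{-1}d\nu$, and (iii) follows.

By (ii), $\lambda s$ is bounded in $L^2$, so $\lambda s-v=s'-\bar vs^2\to0$ in distributions as $\lambda\to\infty$. Finally, $\lambda\int_x^\infty|p|\le\lambda\int_x^L|v|+m(L)$ for every $L>x$. This proves (iv).
\end{proof}

\subsection{A local conservation law}
We will also use the reflection $u(t,-x)$, the translates $u(t,x-a)$, and the boosts
\begin{equation}\label{boost}
u_c(t,x)=e^{-i(cx/2+c^2t/4)}u(t,x+ct),\qquad c\ge0,\ t\ge0.
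\end{equation}
They solve \eqref{NLS} with $V$ replaced by $\V=V(-x)$, $V(x-a)$ and $V(x+ct)$ respectively. In each case
\begin{equation}\label{calV}
|\V'(t,x)|\le B_1x^{-4}\qquad\text{for }x\ge1,
\end{equation}
where $B_1=B$ except for translates, for which $B_1$ depends on $a$.

Until the end of Section \ref{sec:flux}, $u$ is any of these solutions, and constants depend only on $B_1$. From now on $\lambda>0$ is real, and $s,p,S,\ell$ are built from $v=u(t)$. Define
\begin{gather}
\D=\D_\lambda:=2\rho-\Re p^2-2\lambda(2+S)\Re p+2\lambda^2S(1+S),\label{defD}\\
e(x):=\int_x^\infty e^{-\int_x^y(\lambda+2p)}\,\V'(y)s(y)\,dy.\label{defe}
\end{gather}

\begin{lem}\label{lem:cons}
Let $w(t,x)=\chi(x/X(t))$, with $X\ge1$ locally Lipschitz. Then, in the integrated sense,
\begin{align}
\frac d{dt}\int w\Im p&=\int w_t\Im p+\int w'\D-\int w'''\ell-\Re\int w\bar ue,\label{Imlaw}\\
\frac d{dt}\int w\Re p&=\int w_t\Re p+\int w'(2\lambda\Im p+\Im p^2)+\int w''\Im p+\Im\int w\bar ue.\label{Relaw}
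\end{align}
\end{lem}

\begin{proof}
By Lemma \ref{lem:ric}, every integral is continuous in $u\in L^2$. So we may assume $u\in C(H^2)\cap C^1(L^2)$. Then \eqref{diff} shows that $s\in C^1(L^2)$, with
\[
(is_t)'-(\lambda+2p)is_t=-iu_t+i\bar u_ts^2.
\]
Put $g=g_0+g_1s+g_2s^2$, where
\[
g_0=u'+\lambda u,\qquad g_1=2\rho+\V-\lambda^2,\qquad g_2=\bar u'-\lambda\bar u.
\]
By \eqref{ric} and the equation for $u$,
\begin{align*}
g'-(\lambda+2p)g&=(g_0'-\lambda g_0-ug_1)+(g_1'-2ug_2-2\bar ug_0)s+(g_2'+\lambda g_2-\bar ug_1)s^2\\
&=-iu_t+\V's+i\bar u_ts^2.
\end{align*}
Hence $is_t-g$ is an $L^2$ solution of $e'=(\lambda+2p)e-\V's$, and so equals \eqref{defe}. Therefore
\[
ip_t=\bar u(g+e)+\big(\bar u''-(\V+2\rho)\bar u\big)s=(g_2s+\rho)'+\bar ue.
\]
Since $p'=\bar u's+\lambda p-\rho+p^2$, this reads
\[
ip_t=\big(p'+2\rho-2\lambda p-p^2\big)'+\bar ue.
\]
Multiply by $-iw$ and integrate. The real part is \eqref{Relaw}. For the imaginary part, use
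\[
-\int w''\Re p=\lambda\int w'S'-\int w'''\ell,\qquad S'=2(1+S)(\lambda S-\Re p),
\]
both of which follow from Lemma \ref{lem:ric}(ii).
\end{proof}

\begin{lem}\label{lem:pos}
We have $\D\ge|u-\lambda(1+S)s|^2+\lambda^2S^2$. Consequently
\begin{equation}\label{pt}
\lambda S\le\sqrt\D,\quad|u-\lambda s|\le2\sqrt\D,\quad|\Im p|\le|s|\sqrt\D,\quad|u||s|^2\le3\sqrt\D,\quad|s'|\le5\sqrt\D.
\end{equation}
\end{lem}

\begin{proof}
Write $s=r\omega$ with $r=|s|$ and $|\omega|=1$, and let $\bar u\omega=\alpha+i\beta$. Using $r^2(1+S)=S$, we find
\begin{align*}
\D&=(2-r^2)\alpha^2+(2+r^2)\beta^2-2\lambda(2+S)r\alpha+2\lambda^2S(1+S)\\
&=(2-r^2)\big(\alpha-\lambda r(1+S)\big)^2+(2+r^2)\beta^2+\lambda^2S^2.
\end{align*}
This gives the lower bound and the first three inequalities in \eqref{pt}. Next, $|u||s|^2\le\lambda|s|^3+2\sqrt\D\le3\sqrt\D$. The last inequality follows from \eqref{ric}.
\end{proof}

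\begin{lem}\label{lem:err}
For $X\ge1$,
\[
\int_X^\infty|u||e|\lesssim\min\big\{M^{1/2}\lambda^{-1}X^{-7/2},\ M\lambda^{-2}X^{-4}\big\}.
\]
\end{lem}

\begin{proof}
Let $K(x,y)=\exp(-\lambda\int_x^y(1+2S))$. Since $\Re(\lambda+2p)=\lambda(1+2S)-2\ell'$, the exponential in \eqref{defe} has modulus $K(x,y)(1+S(y))/(1+S(x))$. Thus, for $x\ge1$,
\[
|e(x)|\le B_1x^{-4}\int_x^\infty K(x,y)\sqrt{S(1+S)}\,dy.
\]
Now $\int_x^\infty K\,(1+2S)\,dy=1/\lambda$. So $|e(x)|\le B_1x^{-4}/\lambda$, which gives the first bound. By Cauchy--Schwarz we also have
\[
|e(x)|^2\le B_1^2x^{-8}\lambda^{-1}\int_x^\infty e^{-\lambda(y-x)}S(y)\,dy.
\]
Hence $\|e\|_{L^2(X,\infty)}^2\le B_1^2X^{-8}\lambda^{-4}M$ by Lemma \ref{lem:ric}(ii), which gives the second bound.
\end{proof}

\section{Flux estimates}\label{sec:flux}

A \emph{boundary} is a function $X(t)\ge1$ such that $X^2$ is Lipschitz with constant at most $2$. Then $|\dot X|\le1/X$, and
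\begin{equation}\label{cut}
\chi_X'=X^{-1}\vartheta_X^4,\quad|\chi_X''|\lesssim X^{-2}\vartheta_X^3,\quad|\chi_X'''|\lesssim X^{-3}\vartheta_X^2,\quad|\partial_t\chi_X|\le2X^{-1}\chi_X'.
\end{equation}
We define
\[
h_\lambda[X]=\int\chi_X\Im p\,dx,\qquad D_\lambda[X]=\int\chi_X'\,\D_\lambda\,dx.
\]
Note that $|h_\lambda|\le M/\lambda$. Since $\lambda^2S^2\le\D$, Young's inequality gives, for every $\epsilon>0$,
\begin{equation}\label{young}
X^{-3}\int\vartheta_X^2S\le\epsilon D_\lambda[X]+C_\epsilon\lambda^{-2}X^{-4}.
\end{equation}

\subsection{A Morawetz estimate for each $\lambda$}
\begin{prop}\label{prop:mor}
For every boundary $X$ and every $\lambda>0$,
\begin{equation}\label{mor}
\frac d{dt}h_\lambda[X]\ge\frac12D_\lambda[X]-C\lambda^{-2}X^{-4}-\int_X^\infty|u||e|\ge\frac12D_\lambda[X]-C(1+M)\lambda^{-2}X^{-4}.
\end{equation}
\end{prop}

\begin{proof}
We use \eqref{Imlaw}. By \eqref{pt} and \eqref{cut},
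\[
|\partial_t\chi_X||\Im p|\le\tfrac14\chi_X'\D+CX^{-3}\vartheta_X^2S.
\]
Since $\ell\le S$, we also have $|\chi_X'''|\ell\lesssim X^{-3}\vartheta_X^2S$. Now apply \eqref{young} and Lemma \ref{lem:err}.
\end{proof}

For a constant boundary $Y$ we have $\chi_Y'\gtrsim1/Y$ on $[6Y/5,9Y/5]$. Hence
\begin{equation}\label{static}
\int_{t_1}^{t_2}\!\!\int_{6Y/5}^{9Y/5}\D_\lambda\,dx\,dt\lesssim\frac{YM}\lambda+(t_2-t_1)\frac{1+M}{\lambda^2Y^3}.
\end{equation}

\subsection{The signed mass}
The error in \eqref{mor} is not integrable at $\lambda=0$. We therefore move the boundary outwards for small $\lambda$, and set
\[
\Sigma[X]=\int_0^\infty h_\lambda\big[\max\{X,1/\lambda\}\big]\,d\lambda,\qquad\E[X]=\int_{1/X}^\infty D_\lambda[X]\,d\lambda.
\]
The value of $\Sigma[X]$ at time $t$ depends only on $u(t)$ and $X(t)$.

\begin{prop}\label{prop:signed}
With $m=\int_X^\infty\rho$, we have $|\Sigma[X]|\lesssim m+m^{1/2}$. For $t_1<t_2$,
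\begin{equation}\label{signed}
\frac12\int_{t_1}^{t_2}\E[X]\,dt\le\Sigma[X](t_2)-\Sigma[X](t_1)+C(1+M)\int_{t_1}^{t_2}X^{-3}\,dt.
\end{equation}
\end{prop}

\begin{proof}
We have $h_\lambda[X]=\int\chi_X'(x)\,\Im\int_x^\infty p\,dy\,dx$. So Lemma \ref{lem:ric}(iii) gives $\int_0^\infty|h_\lambda[X]|\,d\lambda\le\pi m/2$. For $\lambda<1/X$,
\[
\big|h_\lambda[1/\lambda]-h_\lambda[X]\big|\le\int_X^{2/\lambda}|u|\le(2m/\lambda)^{1/2},
\]
which is integrable on $(0,1)$. This proves the first claim.

The function $\max\{X,1/\lambda\}$ is a boundary. Apply \eqref{mor} to it, discard the nonnegative term $D_\lambda$ when $\lambda<1/X$, and integrate in $t$ and $\lambda$. Since $\int_0^\infty\lambda^{-2}\max\{X,1/\lambda\}^{-4}\,d\lambda=\frac43X^{-3}$, we obtain \eqref{signed}.
\end{proof}

\subsection{The flux of mass}
We first show what $\E$ controls. Let $\varphi=(\chi_X')^{1/2}=X^{-1/2}\vartheta_X^2$ and $\delta_\lambda=D_\lambda[X]+\lambda^{-2}X^{-4}$. By \eqref{pt} and \eqref{young}, the function $b_\lambda=\lambda\varphi s$ satisfies
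\begin{equation}\label{K}
\|\varphi u-b_\lambda\|_{L^2}^2+\lambda^{-2}\|b_\lambda'\|_{L^2}^2\lesssim\delta_\lambda.
\end{equation}

\begin{lem}\label{lem:E}
At each time,
\[
\int\chi_X'\big(|u|^3+X^{-1}|u|^2+X^{-2}|u|\big)\,dx+\int|\xi||\widehat{\varphi u}(\xi)|^2\,d\xi\lesssim\E[X]+X^{-3}.
\]
\end{lem}

\begin{proof}
If $\lambda\le|u(x)|/2$, then $\D_\lambda(x)\ge|u(x)|^2/16$ by \eqref{pt}. So $\int_{1/X}^\infty\D_\lambda(x)\,d\lambda\gtrsim|u(x)|^3$ wherever $|u(x)|\ge4/X$. With Young's inequality, this bounds the first integral.

By \eqref{K}, $\int_{|\xi|\ge\lambda}|\widehat{\varphi u}|^2\lesssim\delta_\lambda$. Integrating over $\lambda\ge1/X$ gives
\[
\int(|\xi|-X^{-1})_+|\widehat{\varphi u}|^2\,d\xi\lesssim\E[X]+X^{-3}.
\]
The remaining term $X^{-1}\|\varphi u\|_{L^2}^2$ has already been bounded.
\end{proof}

The following quantity measures the mass beyond $X$ at frequencies $\lesssim\mu$:
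\[
\mathfrak m_\mu[X]=\frac1\mu\int_\mu^{2\mu}\lambda\int\chi_X\Re p\,dx\,d\lambda.
\]
By Lemma \ref{lem:ric}(iv), at each fixed time,
\begin{equation}\label{mlim}
\lim_{\mu\to0}\mathfrak m_\mu[X]=0,\qquad\lim_{\mu\to\infty}\mathfrak m_\mu[X]=\int\chi_X\rho.
\end{equation}

\begin{prop}\label{prop:flux}
For every boundary $X$, and uniformly in $\mu>0$,
\begin{equation}\label{flux}
\big|\mathfrak m_\mu[X](t_2)-\mathfrak m_\mu[X](t_1)\big|\lesssim\int_{t_1}^{t_2}\big(\E[X]+(1+M)X^{-3}\big)\,dt.
\end{equation}
The same bound holds with $\int\chi_X\rho$ in place of $\mathfrak m_\mu[X]$.
\end{prop}

\begin{proof}
Let $\mathcal R=\E[X]+(1+M)X^{-3}$. We claim that
\begin{equation}\label{claim}
\Big|\frac d{dt}\,\lambda\int\chi_X\Re p\Big|\lesssim\mathcal R+\one_{\lambda\ge1/X}\,\lambda D_\lambda[X].
\end{equation}
The average of the last term over $\lambda\in[\mu,2\mu]$ is at most $2\E[X]$. So \eqref{claim} implies \eqref{flux}, and the statement on the mass follows by letting $\mu\to\infty$.

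Multiply \eqref{Relaw} by $\lambda$. By Lemma \ref{lem:err}, the term containing $e$ is $O(M^{1/2}X^{-7/2})$, which is acceptable. For the other terms we distinguish two cases.

\emph{Case $\lambda<1/X$.} Since $|p|\le|u|$, these terms are bounded by a constant times
\[
\int\chi_X'\big(X^{-2}|u|+X^{-1}|u|^2\big)+X^{-3}\int\vartheta_X^3|u|.
\]
The last term is $\lesssim\int\chi_X'|u|^3+X^{-3}$ by Young's inequality. Lemma \ref{lem:E} now gives \eqref{claim}.

\emph{Case $\lambda\ge1/X$.} Here $\lambda\delta_\lambda\le\lambda D_\lambda+X^{-3}$. Using \eqref{pt}, \eqref{cut}, \eqref{young} and Lemma \ref{lem:E}, we get
\begin{align*}
\lambda\int|\partial_t\chi_X||p|&\lesssim X^{-1}\int\chi_X'|u|\big(|u|+\sqrt\D\big)\lesssim\mathcal R+\lambda D_\lambda,\\
\lambda\int|\chi_X''||\Im p|&\lesssim\lambda\int\chi_X'\D+\lambda X^{-3}\int\vartheta_X^2S\lesssim\lambda\delta_\lambda,\\
\lambda\int\chi_X'|\Im p^2|&\le2\lambda\int\chi_X'|u||s|^2\sqrt\D\lesssim\lambda D_\lambda.
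\end{align*}
It remains to bound $\lambda^2\int\chi_X'\Im p$. By \eqref{ric}, $\Im(\bar ss')=(1+|s|^2)\Im p$. Also $\lambda^2|s|^2|\Im p|\le\lambda\D$ by \eqref{pt}. Hence
\[
\lambda^2\int\chi_X'\Im p=\Im\int\bar b_\lambda b_\lambda'+O(\lambda D_\lambda).
\]
Splitting at $|\xi|=\lambda$ and using \eqref{K} and Lemma \ref{lem:E},
\[
\Big|\Im\int\bar b_\lambda b_\lambda'\Big|\le2\int|\xi||\widehat{\varphi u}|^2+2\lambda\|\varphi u-b_\lambda\|_{L^2}^2+\lambda^{-1}\|b_\lambda'\|_{L^2}^2\lesssim\mathcal R+\lambda\delta_\lambda.
\]
This proves \eqref{claim}.
\end{proof}

\section{Analysis of the radiation}\label{sec:rad}

Let $u$ be an $L^2$ solution of \eqref{NLS}. We work on $x>0$. The results for $x<0$ follow by reflection.

\subsection{The escaping mass}
Take the boundary $X=\sqrt t$ for $t\ge1$. Then $X^{-3}$ is integrable and $\Sigma[\sqrt t]$ is bounded. So \eqref{signed} shows that
\begin{equation}\label{finite}
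\lim_{t\to\infty}\Sigma[\sqrt t]\ \text{ exists},\qquad\int_1^\infty\E[\sqrt t]\,dt<\infty.
\end{equation}
By Proposition \ref{prop:flux}, $\int\chi_{\sqrt t}\,\rho$ converges. The same argument applies to the boosts \eqref{boost}. Thus the limits
\[
m_\pm(c):=\lim_{t\to\infty}\int\chi\Big(\frac{\pm x-ct}{\sqrt t}\Big)\rho(t,x)\,dx
\]
exist for every $c\ge0$. We define
\[
M_\infty:=M-m_+(0)-m_-(0).
\]

\begin{prop}\label{prop:dent}
For $R\ge1$,
\[
\limsup_{t\to\infty}\Big|\int\chi_R\,\rho(t)\,dx-m_+(0)\Big|\lesssim\frac{1+M}R.
\]
\end{prop}

\begin{proof}
Let $t_0\ge2R^2$. On $[t_0/2,2t_0]$ we use the boundary
\[
X(t)^2=\min\{t,\ R^2+2|t-t_0|\}.
\]
It equals $\sqrt t$ at both endpoints and $R$ at $t_0$, and $\int X^{-3}dt\lesssim1/R$. By \eqref{signed} and \eqref{finite},
\[
\int_{t_0/2}^{2t_0}\E[X]\,dt\lesssim\frac{1+M}R+o(1)\qquad\text{as }t_0\to\infty.
\]
Proposition \ref{prop:flux} on $[t_0,2t_0]$ then compares $\int\chi_R\,\rho(t_0)$ with $\int\chi_{\sqrt{2t_0}}\,\rho(2t_0)$, which tends to $m_+(0)$.
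\end{proof}

\subsection{Absence of slowly spreading mass}
\begin{prop}\label{prop:atom}
We have $m_\pm(c)\to m_\pm(0)$ as $c\to0^+$.
\end{prop}

\begin{proof}
Let $\epsilon>0$. By \eqref{finite}, we can choose $T_0$ with
\[
\int_{T_0}^\infty\big(\E[\sqrt t]+(1+M)t^{-3/2}\big)\,dt\le\epsilon.
\]
By \eqref{mlim}, we can then choose $\mu>0$ with $\mathfrak m_\mu[\sqrt t]\le\epsilon$ at $t=T_0$. Proposition \ref{prop:flux} gives
\begin{equation}\label{low}
\mathfrak m_\mu[\sqrt t]\lesssim\epsilon\qquad\text{for all }t\ge T_0.
\end{equation}

By \eqref{pt}, $\rho\le2\lambda^2S+8\D_\lambda$. By Lemma \ref{lem:ric}(ii),
\[
\lambda\int\chi_X\Re p=\lambda^2\int\chi_XS+\lambda\int\chi_X'\ell\ge\lambda^2\int\chi_XS.
\]
Fix $c>0$. For $T$ large and $t\in[T,2T]$, the weight $\chi(x/\sqrt t)-\chi((x-ct)/\sqrt t)$ lies between $0$ and $\chi_{\sqrt t}$, and is supported in $[\sqrt T,3cT]$. Hence
\begin{equation}\label{slow}
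0\le\int\Big[\chi\Big(\frac x{\sqrt t}\Big)-\chi\Big(\frac{x-ct}{\sqrt t}\Big)\Big]\rho\le2\lambda\int\chi_{\sqrt t}\Re p+8\int_{\sqrt T}^{3cT}\D_\lambda\,dx.
\end{equation}
Cover $[\sqrt T,3cT]$ by intervals $[6Y/5,9Y/5]$, with $Y$ in a geometric progression of ratio $3/2$. Summing \eqref{static}, we get
\[
\frac1T\int_T^{2T}\!\!\int_{\sqrt T}^{3cT}\D_\lambda\,dx\,dt\lesssim\frac{cM}\lambda+\frac{1+M}{\lambda^2T^{3/2}}.
\]
Average \eqref{slow} over $t\in[T,2T]$ and $\lambda\in[\mu,2\mu]$, use \eqref{low}, and let $T\to\infty$. The result is
\[
0\le m_+(0)-m_+(c)\lesssim\epsilon+cM/\mu.
\]
Since $\mu$ does not depend on $c$, we may let $c\to0$ and then $\epsilon\to0$.
\end{proof}

\subsection{Pointwise decay}
For $H^1$ data we use an exterior interaction Morawetz estimate, of the kind introduced in \cite{SS}.

\begin{prop}\label{prop:Linf}
If $u_0\in H^1$, then $\sup_{|x|\ge3\sqrt t}|u(t,x)|\to0$ as $t\to\infty$.
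\end{prop}

\begin{proof}
Here constants may depend on $\sup_t\|u(t)\|_{H^1}<\infty$. By approximation, we may compute with $H^2$ solutions. Put
\[
j=\Im(\bar uu'),\qquad\Pi=2|u'|^2+\rho^2,\qquad n=1+\int_{-\infty}^x\rho.
\]
Then $n_t=-2j$ and $j_t=(\frac12\rho''-\Pi)'-V'\rho$. With $X=\sqrt t$ and $I=\int\chi_Xnj$, integration by parts gives
\begin{align*}
\dot I={}&\int\chi_X\big(\rho\Pi-2j^2+\tfrac12\rho'^2\big)+\int\chi_X'n\Pi\\
&+\int(\partial_t\chi_X)nj-\int\chi_X''\rho^2-\frac12\int\chi_X'''n\rho-\int\chi_XnV'\rho.
\end{align*}
Since $j^2\le\rho|u'|^2$, the first integral is at least $\int\chi_X\rho^3$. By \eqref{cut} and Young's inequality,
\begin{gather*}
|\partial_t\chi_X||j|+|\chi_X'''|\rho\le\chi_X'\big(|u'|^2+\tfrac12\rho^2\big)+CX^{-5}\one_{[X,2X]},\\
|\chi_X''|\le\tfrac12\chi_X'+CX^{-5}.
\end{gather*}
The term containing $V'$ is $O(X^{-4})$. Hence $\dot I\ge\int\chi_X\rho^3-Ct^{-2}$. As $I$ is bounded, this and its reflection give
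\[
\int_1^\infty\!\!\int_{|x|\ge2\sqrt t}|u|^6\,dx\,dt<\infty.
\]
Finally, $u$ is uniformly continuous on $\R^2$, because $u\in L^\infty H^1$ and $u_t\in L^\infty H^{-1}$. The claim follows.
\end{proof}

\section{The attractor}\label{sec:att}

\subsection{Uniform bounds and compactness}
\begin{prop}\label{prop:L2}
The set $\A$ is compact in $L^2$ and satisfies \eqref{tail}.
\end{prop}

\begin{proof}
Let $U$ be a trapped solution of mass $M$. Given $t_0\in\R$ and $R\ge1$, use the boundary $X^2=R^2+|t-t_0|$. As $t\to\pm\infty$ the mass beyond $X(t)$ tends to zero. So $\Sigma[X]\to0$ by Proposition \ref{prop:signed}, and \eqref{signed} gives $\int_\R\E[X]\,dt\lesssim(1+M)/R$. Proposition \ref{prop:flux} and reflection now yield
\begin{equation}\label{tailM}
\sup_{t}\int_{|x|\ge2R}|U(t)|^2\le\frac{C_0(1+M)}R,\qquad C_0=C_0(V)\ge1.
\end{equation}

Next we bound $M$. Let $L=2C_0$. Apply the first inequality in \eqref{mor} to the translate $U(t,x-12L)$, with $\lambda=1$ and the constant boundary $8L$. In the original variable, the weight $\chi_{8L}'$ is bounded below on $[-2L,2L]$. We use the first bound of Lemma \ref{lem:err}, together with $\rho\le2+8\D_1$ and $|h_1|\le M$. Averaging in time, we obtain
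\[
\limsup_{T\to\infty}\frac1T\int_0^T\!\!\int_{|x|\le2L}|U|^2\,dx\,dt\le C(1+M^{1/2}).
\]
With \eqref{tailM}, this gives $M\le C(1+M^{1/2})+\frac12(1+M)$. Hence $M$ is bounded in terms of $V$ alone, and \eqref{tail} follows.

Finally, let $U_n$ be trapped solutions. After passing to a subsequence, $U_n(0)\rightharpoonup U(0)$ and the masses converge to some $M'$. By Lemma \ref{lem:weak} and \eqref{tail}, a further subsequence satisfies $U_n(t)\to U(t)$ in $L^2$ for almost every $t$. So $U$ has mass $M'$, and it obeys \eqref{tail} for all $t$ by continuity. Thus $U$ is trapped, and $U_n(0)\to U(0)$ strongly.
\end{proof}

\subsection{Regularity}
\begin{prop}\label{prop:reg}
The set $\A$ is bounded in $H^{5/4}$.
\end{prop}

\begin{proof}
Let $U$ be trapped and $0<\tau\le1$. Put
\[
U_\tau(t,x)=U(t,x+\tau),\qquad d=U_\tau-U,\qquad b=\sup_t\|d(t)\|_{L^2}.
\]
Then $id_t+d''=F$, where
\[
|F|\lesssim\big(|V|+|U|^2+|U_\tau|^2\big)|d|+\tau\jx^{-4}|U_\tau|.
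\]
On each unit time interval $I$, the norm of $U$ in $L^4_tL^\infty_x$ is bounded uniformly over $\A$. So $\|F\|_{L^1(I;L^2)}\lesssim b+\tau$. Let $\gamma(t)=\|d(t)\|_{L^\infty}+\tau$. The Strichartz estimate and \eqref{tail} give
\begin{equation}\label{gamma}
\|\gamma\|_{L^4(I)}\lesssim b+\tau,\qquad\|F(t)\|_{L^1(|x|\ge y)}\lesssim\frac{\gamma(t)}{1+y}\quad\text{for }y\ge0.
\end{equation}

For dyadic $N\ge1$, let $P_N^+$ be a smooth Littlewood--Paley projection to $\xi\in[N/2,2N]$. Let $g$ be supported in $x\ge0$ with $\|g\|_{L^2}=1$, and let $G(t)=e^{it\partial_{xx}}P_N^+g$. By non-stationary phase, the kernel of $e^{it\partial_{xx}}P_N^+$ is $O(N(1+N^2t+N|x-y|)^{-3})$ when $t\ge0$ and $x-y\le Nt/2$. Hence
\[
|G(t,x)|\lesssim N^{1/2}(1+N^2t)^{-2}\qquad\text{for }x\le Nt/2.
\]
The orbit of $d$ is precompact in $L^2$ and $G(t)\rightharpoonup0$, so $(G(t),d(t))\to0$ as $t\to\infty$. Therefore, by \eqref{gamma},
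\[
|(g,P_N^+d(0))|\le\int_0^\infty|(G,F)|\,dt\lesssim\int_0^\infty\gamma(t)\Big[\frac{\|G(t)\|_{L^\infty}}{1+Nt}+\frac{N^{1/2}}{(1+N^2t)^2}\Big]dt.
\]
We have $\|G\|_{L^4_tL^\infty_x}\lesssim1$. H\"older's inequality on unit intervals gives $\|\gamma(t)(1+Nt)^{-1}\|_{L^{4/3}}\lesssim N^{-1/2}(b+\tau)$. It also bounds the contribution of the second term in brackets by $N^{-1}(b+\tau)$.

If $g$ is supported in $x\le0$, we argue in the same way with $t\to-\infty$. Negative frequencies are symmetric, and the initial time is arbitrary. So the projections $P_N$ to $|\xi|\sim N$ satisfy
\begin{equation}\label{PN}
\sup_t\|P_Nd(t)\|_{L^2}\lesssim N^{-1/2}(b+\tau).
\end{equation}
The frequencies below $K$ contribute $O(K\tau)$ to $\|d\|_{L^2}$. Hence $b\lesssim K\tau+K^{-1/2}(b+\tau)$, and a large fixed $K$ gives $b\lesssim\tau$. Dividing \eqref{PN} by $\tau$ and letting $\tau\to0$, we get $\|P_NU'(t)\|_{L^2}\lesssim N^{-1/2}$. This proves the proposition.
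\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Part (i) follows from Propositions \ref{prop:L2} and \ref{prop:reg} by interpolation.

For (ii), let $t_n\to\infty$ with $u(t_n)\rightharpoonup U_0$, and let $U$ be the solution with data $U_0$. By Lemma \ref{lem:weak}, a subsequence satisfies $u(t_n+t)\to U(t)$ in $L^2_{\rm loc}$ for almost every $t$. Proposition \ref{prop:dent} and its reflection give
\[
\Big|\int\big(1-\chi_R(|x|)\big)|U(t)|^2\,dx-M_\infty\Big|\lesssim\frac{1+M}R,\qquad R\ge1.
\]
By continuity this holds for all $t$. Letting $R\to\infty$, we see that $U$ has mass $M_\infty$. The same inequality then shows that $U$ is trapped. Thus $\Omega(u)\subset\A$.

By the definition of $m_\pm(\delta)$,
\[
\limsup_{t\to\infty}\int_{|x|\le\delta t}\rho\le M-m_+(\delta)-m_-(\delta).
\]
Expanding the square and using weak convergence, we obtain
\begin{equation}\label{strong}
\limsup_{n\to\infty}\big\|\one_{|x|\le\delta t_n}u(t_n)-U_0\big\|_{L^2}^2\le\sum_\pm\big(m_\pm(0)-m_\pm(\delta)\big).
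\end{equation}
The right side does not depend on the sequence, and it tends to zero with $\delta$ by Proposition \ref{prop:atom}. Every sequence $t_n\to\infty$ has a subsequence along which $u(t_n)$ converges weakly. This proves \eqref{conv}.

For (iii), let $u_0\in H^1$ and take $t_n$ and $U_0$ as above. By \eqref{strong}, $u(t_n)-U_0\to0$ in $L^2(|x|\le4\sqrt{t_n})$. This difference is bounded in $H^1$, so it tends to zero uniformly on $|x|\le3\sqrt{t_n}$. Elsewhere we use Proposition \ref{prop:Linf} and the decay of $U_0$. Hence
\begin{equation}\label{strongLinf}
\|u(t_n)-U_0\|_{L^\infty}\to0,
\end{equation}
which proves (iii).\qed

\section{Trapped solutions of small mass}\label{sec:small}

In this section $V$ is as in Theorem \ref{thm:small}, and we write $f(u)=2|u|^2u$. The constant $\kappa>0$ is the one fixed in Appendix \ref{app:bound}.

\begin{prop}\label{prop:liou}
Every trapped solution of sufficiently small mass has the form $e^{-iE[z_0]t}Q[z_0]$.
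\end{prop}

\begin{proof}
Let $U$ be such a solution, and put $z=(\phi,U)$ and $\eta=U-Q[z]$. Then $(\phi,\eta)=0$. Since $\A$ is bounded in $H^1$, we have $|z|+\|\eta\|_{L^\infty}\le\epsilon$ for all $t$, where $\epsilon\to0$ with the mass.

\emph{Modulation.} Using \eqref{Qeq} and $\mathrm DQ[z](iz)=iQ[z]$, we find
\[
i\eta_t=H\eta+f(\eta)+G,\qquad G=f(Q+\eta)-f(Q)-f(\eta)-i\,\mathrm DQ(\dot z+iEz).
\]
Pairing with $\phi$ gives
\begin{equation}\label{mod}
i(\dot z+iEz)=\big(\phi,f(Q+\eta)-f(Q)\big).
\end{equation}
Let $n(t)^2=\int e^{-\kappa|x|}|\eta|^2$. By \eqref{Qdec} and \eqref{mod}, $|G|\lesssim\epsilon^2e^{-\kappa|x|}(|\eta|+n)$.

\emph{Virial estimate.} Fix a smooth $g\ge0$ with $g=|x|$ for $|x|\ge1$. For large $L$, set
\[
\zeta=e^{-g/L},\qquad a=\int_0^x\zeta^2,\qquad w=\zeta\eta,\qquad Z^2=\|w'\|_{L^2}^2+n^2.
\]
The constants below do not depend on $L$ unless indicated. The fundamental theorem of calculus gives $|w|\lesssim\jx^{1/2}Z$. Hence
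\begin{equation}\label{etaZ}
|\eta|\lesssim e^{|x|/L}\jx^{1/2}Z,\qquad|\eta'|\lesssim e^{|x|/L}\big(|w'|+L^{-1}\jx^{1/2}Z\big).
\end{equation}
The functional $\mathcal I=\int a\Im(\bar\eta\eta')$ satisfies $|\mathcal I|\lesssim L\|\eta\|_{L^2}$ and
\[
\dot{\mathcal I}=2\int|w'|^2+\int(\log\zeta)''|w|^2+\int a'|\eta|^4-\int aV'|\eta|^2+\Re\int\bar G(2a\eta'+a'\eta).
\]
The third term is nonnegative. The second and fourth are $O(n^2)$, since $|a|\le|x|$. The last is $O(\epsilon^2Z^2)$ by \eqref{etaZ}. So, for $\epsilon$ small,
\begin{equation}\label{vir}
Z^2\le\dot{\mathcal I}+Cn^2.
\end{equation}

\emph{Smoothing estimate.} Let $\beta=1-\chi_L(|x|)$ and $v=\beta\eta$. Then $iv_t=Hv+F$, with
\[
F=\beta\big(f(\eta)+G\big)+2\beta'\eta'+\beta''\eta.
\]
On an interval $I=[t_1,t_2]$, the bounds \eqref{etaZ} give
\[
\|F\|_{L^1_xL^2_t(I)}\lesssim\big(\epsilon^2L^{3/2}+L^{-1/2}\big)\|Z\|_{L^2(I)}.
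\]
We decompose $\eta=P_cv+(\phi,v)\phi+(1-\beta)\eta$, where $P_c$ is the projection onto $\phi^\perp$. Note that $(\phi,v)=-(\phi,(1-\beta)\eta)$. By \eqref{etaZ}, the last two terms of the decomposition contribute $O(L^{-1}Z)$ to $n$. Lemma \ref{lem:smooth} therefore yields
\[
\|n\|_{L^2(I)}\lesssim\|\eta(t_1)\|_{L^2}+\big(\epsilon^2L^{3/2}+L^{-1/2}\big)\|Z\|_{L^2(I)}.
\]

\emph{Conclusion.} Insert this into \eqref{vir}, and choose first $L$ large and then $\epsilon$ small. We obtain
\begin{equation}\label{Zfinal}
\int_{t_1}^{t_2}Z^2\,dt\le C_L\big(\|\eta(t_1)\|_{L^2}+\|\eta(t_2)\|_{L^2}\big).
\end{equation}
In particular $n\in L^2(\R)$. So there are sequences $t_1\to-\infty$ and $t_2\to\infty$ along which $n\to0$. The tails of $\eta$ are uniformly small, so $\|\eta\|_{L^2}\to0$ along these sequences. Then \eqref{Zfinal} gives $\eta\equiv0$, and \eqref{mod} gives $\dot z=-iE[z]z$.
\end{proof}

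\begin{proof}[Proof of Theorem \ref{thm:small}]
By Theorem \ref{thm:main} and Proposition \ref{prop:liou}, every element of $\Omega(u)$ is a ground state $Q[z_0]$ of mass $M_\infty$. The mass determines $|z_0|$. If $u(t_n)\rightharpoonup Q[z_0]$, then $z(t_n)\to z_0$. Hence $|z(t)|$ converges, and the remaining claims follow from \eqref{strong} and \eqref{strongLinf}.
\end{proof}

\appendix
\section{Bound states and a linear estimate}\label{app:bound}

Let $V$ be as in Theorem \ref{thm:small}, with $H\phi=E_0\phi$. We recall the small ground states; see \cite{GNT}, \cite{Mi} and \cite[Appendix A]{Ch}. For small $z\in\mathbb C$ there are
\[
Q[z]=z\big(\phi+q(|z|^2)\big),\qquad E[z]\in\R,
\]
where $q$ and $E$ are smooth functions of $|z|^2$, $q(0)=0$, $E[0]=E_0$ and $(\phi,q)=0$. They satisfy
\begin{equation}\label{Qeq}
HQ+2|Q|^2Q=EQ.
\end{equation}
One obtains them from the implicit function theorem in an exponentially weighted $H^2$ space. Let $\mathrm DQ$ denote the real differential in $z$. We fix $\kappa>0$ so small that
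\begin{equation}\label{Qdec}
|Q[z]|\lesssim|z|e^{-\kappa|x|},\qquad|\phi|+|\mathrm DQ[z]|+\jx|V'|\lesssim e^{-\kappa|x|}.
\end{equation}
The mass $|z|^2(1+\|q\|_{L^2}^2)$ is strictly increasing in $|z|$ near zero.

\begin{lem}\label{lem:smooth}
If $iv_t=Hv+F$ on $I=[t_1,t_2]$, then
\[
\big\|e^{-\kappa|x|/2}P_cv\big\|_{L^2(I\times\R)}\lesssim\|v(t_1)\|_{L^2}+\|F\|_{L^1_xL^2_t(I)}.
\]
\end{lem}

\begin{proof}
We use the following facts from Deift--Trubowitz \cite{DT}. For $\Im k\ge0$, the Jost solutions $e^{\pm ikx}\mathsf m_\pm(x,k)$ satisfy $|\mathsf m_\pm|\lesssim1+\max\{\mp x,0\}$. Their Wronskian $W(k)$ is continuous, and $|W(k)|\sim2|k|$ at infinity. As there is no resonance at zero, $W$ vanishes only at $k=i\sqrt{-E_0}$.

Up to a sign, the kernel of $(H-k^2)^{-1}$ is
\[
W(k)^{-1}e^{ik|x-y|}\,\mathsf m_+(\max\{x,y\},k)\,\mathsf m_-(\min\{x,y\},k).
\]
It is therefore $O(\jx)$, uniformly in $y$ and in $k^2$ away from $E_0$. The kernel of $(H-\tau)^{-1}P_c$ is analytic near $\tau=E_0$. By the maximum principle, it is $O(\jx)$ uniformly in $y$ and in $\tau\notin[0,\infty)$.

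In particular, $e^{-\kappa|x|/2}(H-\tau)^{-1}P_c\,e^{-\kappa|x|/2}$ is uniformly bounded on $L^2$. This gives the homogeneous estimate by Kato's smoothing theorem \cite{Ka}. For the Duhamel term, extend $F$ by zero, multiply by $e^{-\sigma t}$ with $\sigma>0$, and take the Fourier transform in $t$. The kernel bound, Minkowski's inequality and Plancherel's theorem bound the $L^2_t$ norm at $x$ by $C\jx\|e^{-\sigma t}F\|_{L^1_xL^2_t}$. Now let $\sigma\to0$.
\end{proof}

\section{Wellposedness}

We use the following standard facts, valid for bounded real $V$; see \cite{Ts} and \cite[Chapters 4--5]{Ca}. For $u_0\in L^2$, equation \eqref{NLS} has a unique solution in $C(\R;L^2)\cap L^4_{\rm loc}(\R;L^\infty)$. Its mass is conserved, and its $L^4_tL^\infty_x$ norm on unit intervals is bounded in terms of the mass. The flow is continuous in $L^2$ and in $H^1$. By conservation of energy, $H^1$ solutions are bounded in $H^1$. Data in $H^2$ give solutions in $C(H^2)\cap C^1(L^2)$.

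\begin{lem}\label{lem:weak}
Let $u_n$ and $U$ be solutions with $u_n(0)\rightharpoonup U(0)$ in $L^2$. Then $u_n\to U$ in $L^2_{\rm loc}(\R^2)$.
\end{lem}

\begin{proof}
On a bounded time interval, $Vu_n+2|u_n|^2u_n$ is bounded in $L^2_{t,x}$. By local smoothing for the free flow, $u_n$ is bounded in $L^2_tH^{1/2}_{\rm loc}$. Also, $\partial_tu_n$ is bounded in $L^2_tH^{-2}$. By the Aubin--Lions lemma, a subsequence converges in $L^2_{\rm loc}(\R^2)$ and in $C_tH^{-3}_{\rm loc}$. Since $u_n$ is bounded in $L^6_{t,x}$, the cubic terms converge in $L^1_{\rm loc}$. The limit lies in $L^\infty_tL^2_x\cap L^4_tL^\infty_x$ and solves \eqref{NLS} with data $U(0)$. By uniqueness it equals $U$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ca} T. Cazenave, \emph{Semilinear Schr\"odinger equations}. Courant Lecture Notes 10, Amer. Math. Soc., 2003.
\bibitem{Ch} G. Chen, Long-time dynamics of small solutions to $1d$ cubic nonlinear Schr\"odinger equations with a trapping potential. arXiv preprint, June 2021.
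\bibitem{CP} G. Chen and F. Pusateri, The 1d nonlinear Schr\"odinger equation with a weighted $L^1$ potential. arXiv:1912.10949.
\bibitem{XC} X. Chen, Failure of fixed-profile modified scattering and generalized modified scattering for the 1D defocusing cubic NLS. arXiv:2608.02534.
\bibitem{CM} S. Cuccagna and M. Maeda, On selection of standing wave at small energy in the 1D cubic Schr\"odinger equation with a trapping potential. arXiv:2109.08108.
\bibitem{CM2} S. Cuccagna and M. Maeda, Asymptotic stability of kink with internal modes under odd perturbation. \emph{NoDEA} 30 (2023).
\bibitem{Dei} P. Deift, Some open problems in random matrix theory and the theory of integrable systems. II. \emph{SIGMA} 13 (2017), Paper 016.
\bibitem{DT} P. Deift and E. Trubowitz, Inverse scattering on the line. \emph{Comm. Pure Appl. Math.} 32 (1979), 121--251.
\bibitem{DZ} P. Deift and X. Zhou, Long-time asymptotics for solutions of the NLS equation with initial data in a weighted Sobolev space. \emph{Comm. Pure Appl. Math.} 56 (2003), 1029--1077.
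\bibitem{DZ2} P. Deift and X. Zhou, Perturbation theory for infinite-dimensional integrable systems on the line. A case study. \emph{Acta Math.} 188 (2002), 163--262.
\bibitem{Den} S. Denisov, Continuous analogs of polynomials orthogonal on the unit circle and Krein systems. \emph{Int. Math. Res. Surv.} (2006).
\bibitem{GPR} P. Germain, F. Pusateri and F. Rousset, The nonlinear Schr\"odinger equation with a potential. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018), 1477--1530.
\bibitem{GNT} S. Gustafson, K. Nakanishi and T.-P. Tsai, Asymptotic stability and completeness in the energy space for nonlinear Schr\"odinger equations with small solitary waves. \emph{Int. Math. Res. Not.} (2004), 3559--3584.
\bibitem{HKV} B. Harrop-Griffiths, R. Killip and M. Vi\c san, Sharp well-posedness for the cubic NLS and mKdV in $H^s(\R)$. arXiv:2003.05011.
\bibitem{IT} M. Ifrim and D. Tataru, Global solutions for 1D cubic defocusing dispersive equations: Part I. \emph{Forum Math. Pi} 11 (2023).
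\bibitem{Ka} T. Kato, Wave operators and similarity for some non-selfadjoint operators. \emph{Math. Ann.} 162 (1966), 258--279.
\bibitem{KMM} M. Kowalczyk, Y. Martel and C. Mu\~noz, Soliton dynamics for the 1D NLKG equation with symmetry and in the absence of internal modes. arXiv:1903.12460.
\bibitem{Mi} T. Mizumachi, Asymptotic stability of small solitary waves to 1D nonlinear Schr\"odinger equations with potential. \emph{J. Math. Kyoto Univ.} 48 (2008), 471--497.
\bibitem{SS} A. Soffer and G. Stewart, Scattering and localized states for defocusing nonlinear Schr\"odinger equations with potential. arXiv:2402.11366.
\bibitem{StS} G. Stewart and A. Soffer, Weakly localized states of one dimensional Schr\"odinger equations have localized energy. arXiv:2510.16283.
\bibitem{Tao04} T. Tao, On the asymptotic behavior of large radial data for a focusing non-linear Schr\"odinger equation. \emph{Dyn. Partial Differ. Equ.} 1 (2004), 1--48.
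\bibitem{Tao08} T. Tao, A global compact attractor for high-dimensional defocusing non-linear Schr\"odinger equations with potential. arXiv:0805.1544.
\bibitem{Ts} Y. Tsutsumi, $L^2$-solutions for nonlinear Schr\"odinger equations and nonlinear groups. \emph{Funkcial. Ekvac.} 30 (1987), 115--125.
\bibitem{ZS} V. E. Zakharov and A. B. Shabat, Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media. \emph{Soviet Phys. JETP} 34 (1972), 62--69.
\end{thebibliography}
\end{document}
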